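\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CF}{\mathcal F}
\newcommand{\CU}{\mathcal U}
\newcommand{\CP}{\mathcal P}
\newcommand{\sM}{\mathsf M}
\newcommand{\sS}{\mathsf S}
\newcommand{\la}{\lambda}
\newcommand{\wc}{\operatorname{wc}}
\newcommand{\ct}{\operatorname{ct}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\begin{abstract}
Let $\mathfrak M(r,n)$ be the moduli space of framed torsion free sheaves on $\mathbb P^2$, so that $\mathfrak M(1,n)$ is the Hilbert scheme of $n$ points in the plane. For unitary values of the parameters, the equivariant quantum cohomology of $\mathfrak M(r,n)$ has simple spectrum. We compute the monodromy of this spectrum along the unit circle in the K\"ahler torus. Passing a primitive $b$-th root of unity permutes the eigenlines by the extended Mullineux map for $e=rb$. For Hilbert schemes this is the wall-crossing bijection of the rational Cherednik algebra. This proves, for Hilbert schemes, the conjecture of \cite[Section 1.13]{hkrw} that the monodromy of the spectrum of quantum cohomology is given by wall-crossing. The main tool is a rigidity theorem for Stokes data, which expresses the monodromy as the relative position of two flags.
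\end{abstract}

\title{Quantum cohomology of ADHM spaces and the Mullineux involution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Crystals and monodromy}
Halacheva, Kamnitzer, Rybnikov and Weekes \cite{hkrw} showed that the eigenlines of Gaudin algebras form crystals, and that their monodromy over real parameters is given by Sch\"utzenberger involutions. Krylov, Mashanova-Golikova and Rybnikov \cite{kmr} proved analogous results for Bethe subalgebras in the Yangian of $\mathfrak{sl}_n$. They deduced a description of the monodromy of the spectrum of quantum cohomology for quiver varieties of finite type $A$.

Both results are evidence for a general conjecture; see \cite[Section 1.13]{hkrw} and the last section of \cite{kmr}. For a symplectic resolution, the monodromy of the spectrum of quantum cohomology along the real locus should agree with the bijections that wall-crossing functors induce on simple modules over the quantizations. This is the semiclassical counterpart of the conjecture of Bezrukavnikov and Okounkov on the monodromy of the quantum connection.

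The basic example beyond finite type is the Hilbert scheme of points in the plane. The method of \cite{hkrw,kmr} obtains Kashiwara operators from walls on which an $\mathfrak{sl}_2$ appears. The Hilbert scheme has no such walls: its singular parameters are roots of unity, and these are attached to a Heisenberg algebra. We settle this case by a different method, and compute the monodromy for all ADHM spaces.

\subsection{Spectra of ADHM spaces}
Let $X=\mathfrak M(r,n)$ be the moduli space of rank $r$ torsion free sheaves on $\mathbb P^2$ with $c_2=n$, framed along a line. It is acted on by $T=(\C^\times)^2\times(\C^\times)^r$. We write $t=(t_1,t_2,u_1,\dots,u_r)$ for the equivariant parameters and set $\hbar=t_1+t_2$. Let $q$ be $(-1)^r$ times the Novikov variable, and let $QH(q,t)$ be the algebra of operators of quantum multiplication.

A \emph{chamber} is a connected component $\mathfrak C$ of the set of $(a,u)\in\R\times\R^r$ with $a>0$ and $u_c-u_d\notin\Z a$ for $c\ne d$. We fix a chamber and let $\CU$ be the convex cone of all $t$ with
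\[
t_1=a+i\kappa/2,\qquad t_2=-a+i\kappa/2,\qquad (a,u)\in\mathfrak C,\quad \kappa\in\R .
\]
Up to a common factor $i$, this is the type of reality condition used in \cite{kmr}. We take $q=e^{2\pi i\theta}$ with $\theta\in\R$. The \emph{walls} are the roots of unity of order at most $n$, and also the corresponding values of $\theta$.

The chamber determines an $r$-core. The $T$-fixed points of $X$ are then labeled by the set $\CP$ of partitions with this $r$-core and with $r$-weight $n$ (Section \ref{abacus}). For $r=1$ this is the set of all partitions of $n$.

\begin{thmx}\label{A}{\em (Proposition \ref{simple} and Theorem \ref{main})}
For $t\in\CU$ and all $q$ on the unit circle outside a finite set, $QH(q,t)$ acts by normal operators with simple spectrum. Its eigenlines extend analytically to all $\theta\in\R$. Letting $\kappa\to0$ labels them by $\CP$, and the labels are constant between consecutive walls.
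\end{thmx}

\subsection{Wall-crossing bijections}
Let $e\geqslant1$. A partition $\mu$ is \emph{$e$-restricted} if $\mu_j-\mu_{j+1}<e$ for all $j$. For $e\geqslant 2$, these partitions label the simple modules $D_\mu$ of the Hecke algebras of the symmetric groups at a primitive $e$-th root of unity. Twisting by the sign automorphism sends $D_\mu$ to $D_{\mathsf m_e(\mu)}$. The map $\mathsf m_e$ is the \emph{Mullineux involution}; see \cite{fk,br} for its combinatorial description. We put $\mathsf m_1(\varnothing)=\varnothing$.

Every partition is uniquely a componentwise sum $\la=\mu+e\nu$ with $\mu$ $e$-restricted. Writing a prime for transposition, define the \emph{extended Mullineux map} by
\[
\wc_e(\mu+e\nu)=\bigl(\mathsf m_e(\mu)+e\nu'\bigr)'.
\]

\begin{thmx}\label{B}{\em (Theorem \ref{main})}
Let $t\in\CU$ with $\kappa>0$. Let $\theta_0$ be a wall with denominator $b$, and put $e=rb$. The eigenline labeled $\la$ for $\theta>\theta_0$ continues to the eigenline labeled $\wc_e(\la)$ for $\theta<\theta_0$.
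\end{thmx}

The Hilbert scheme is quantized by the rational Cherednik algebras $H_c(S_n)$. Let $c>0>c'$ be rational numbers with denominator $b$ and $c-c'\in\Z$. The wall-crossing functor between their categories $\mathcal O$ is a perverse equivalence, so it induces a permutation of the partitions of $n$. Losev \cite[Corollary 5.7]{lo} proved that this permutation is $\wc_b$. Here the sign of $c$ is such that the trivial representation labels the simple module of minimal support for $c=1/n$. Theorem \ref{B} for $r=1$ therefore gives the following.

\begin{thmx}\label{Cthm}
The monodromy of the spectrum of the equivariant quantum cohomology of $\operatorname{Hilb}^n(\C^2)$ across each wall is the wall-crossing bijection for the rational Cherednik algebra of $S_n$.
\end{thmx}

\begin{Ex}
For $r=1$, $n=4$ and $\theta_0=1/2$ we get
\[
(4)\mapsto(2,2)\mapsto(1^4)\mapsto(4),\qquad (3,1)\leftrightarrow(2,1,1).
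\]
This cannot be read off from the order of the eigenvalues of the divisor, since the branches labeled $(3,1)$ and $(2,2)$ cross. Indeed, in the notation of Section \ref{abacus}, the limiting operator $J+sN_2$ has the double eigenvalue $6$ at $s=2$.
\end{Ex}

\begin{Rem}
We do not prove the conjecture for arbitrary symplectic resolutions. For $r>1$ we compute the monodromy, but we do not compare it with wall-crossing for quantized ADHM spaces.
\end{Rem}

\subsection{Monodromy as a relative position of flags}
Near a wall and for large $a$, the quantum connection degenerates to
\[
\frac{d\Psi}{dy}=\Bigl(K+\frac{k\Omega}{y}\Bigr)\Psi ,
\]
where $K$ is real diagonal, $\Omega$ is Hermitian and $k=\hbar$. Ordering the basis by the eigenvalues of $K$ gives two opposite flags. They induce two flags on each graded piece of the filtration by eigenvalues of $\Omega$.

\begin{thmx}\label{D}{\em (Theorem \ref{rigid})}
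Suppose that this equation is periodic in $k$ up to gauge equivalence, and that its scattering matrix along the imaginary axis approaches a permutation as $k\to i\infty$. Then this permutation is the relative position of the induced flags.
\end{thmx}

The precise hypotheses are in Section \ref{pencils}. The proof uses Carlson's uniqueness theorem to carry information from $k=i\infty$ to $k=0$. In our case the relative position is computed by the characters of simple modules over $q$-Schur algebras. To reach the limiting equation we use shift operators, which show that transition probabilities across a wall are almost independent of $a$.

\subsection{Earlier work}
Quantum multiplication by the divisor was computed by Okounkov and Pandharipande \cite{op1} for $r=1$, and by Maulik and Okounkov \cite{mo} in general. The monodromy of the quantum \emph{connection} of the Hilbert scheme was studied in \cite{op2,sm}. Its wall operators are related to the quantum Fock space by the conjecture of Gorsky and Negu\c t \cite{gn}, proved by Kononov and Smirnov \cite{ks}. The closest work known to us is the recent preprint \cite{qm}, which relates a square root of the monodromy of the connection at a root of unity to a $q$-version of the Mullineux involution. Our theorems concern the spectrum, and we do not use these descriptions of the monodromy of the connection.

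The idea that crystal limits of monodromy are governed by spectra goes back to Varchenko \cite{va}; for Stokes matrices it is due to Xu \cite{xu}. The description of a combinatorial bijection by the relative position of flags follows Steinberg \cite{st}.

\subsection{Structure of the paper}
Section \ref{qh} recalls the quantum cohomology of $X$ and proves the simplicity of the spectrum. Section \ref{shift} deals with shift operators. Section \ref{pencils}, which is independent of the geometry, proves Theorem \ref{D}. Section \ref{root} studies the limiting equation at a root of unity. Section \ref{monodromy} computes the monodromy.

\section{Quantum cohomology of ADHM spaces}\label{qh}

\subsection{Fock space and the abacus}\label{abacus}
Let $\Lambda=\C[p_1,p_2,\dots]$, with the Hermitian form for which the Schur functions $s_\la$ are orthonormal. For $l\geqslant 1$ the operators $\alpha_{-l}=p_l$ and $\alpha_l=l\,\partial/\partial p_l$ are adjoint. The \emph{beads} of $\la$ are the integers $\la_j-j$. By the Murnaghan--Nakayama rule, $\alpha_{\mp l}$ is a signed sum over the ways of moving one bead from $x$ to an empty position $x\pm l$. Let $\ct(\la)$ be the sum of the contents of the boxes of $\la$. Moving a bead from $x$ to $x+l$ increases $\ct$ by $(x+1)+\dots+(x+l)$.

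Let $\CF$ be the degree $n$ part of $\Lambda^{\otimes r}$. Write $\alpha^c_l$ for the operators in the $c$-th factor, and put $\beta_l=\sum_c\alpha^c_l$. Let $J$ and $L_c$ act on $s_{\la^1}\otimes\dots\otimes s_{\la^r}$ by $\sum_c\ct(\la^c)$ and $|\la^c|$ respectively.

The chamber $\mathfrak C$ contains a point $(r,m_1,\dots,m_r)$ such that the $m_c$ are integers, pairwise incongruent modulo $r$, with sum $r(r-1)/2$. It defines a cocharacter and a diagonal operator
\[
\sigma=(r,-r,m_1,\dots,m_r)\in\CU,\qquad K=rJ+\sum_c m_cL_c .
\]
To $(\la^1,\dots,\la^r)$ attach the partition $\la$ with beads $m_c+r(\la^c_j-j)$. This is a bijection onto the set $\CP$ of partitions with a fixed $r$-core and $r$-weight $n$, and every $r$-core comes from some chamber. For suitable signs, the map $s_{\la^1}\otimes\dots\otimes s_{\la^r}\mapsto\pm s_\la$ takes $\beta_l$ to $\alpha_{rl}$; see \cite[Section 2.7]{jk}. We use it to regard $\CF$ as the span of the $s_\la$, $\la\in\CP$. The eigenvalue of $K$ on $s_\la$ is $K_\la=\ct(\la)/r+\mathrm{const}$.

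An \emph{$e$-block} is the set of all partitions with a given size and $e$-core. Put $N_e=\sum_{l\geqslant1}\alpha_{-el}\alpha_{el}$. This operator multiplies a monomial $p_\mu$ by the sum of those parts of $\mu$ that are divisible by $e$.

\begin{Lem}\label{beads}
$(a)$ If $\la\neq\mu$ and $\ct(\la)=\ct(\mu)$, then the $(\la,\mu)$ entries of $\alpha^c_{-l}\alpha^d_l$ and of $N_e$ vanish.

$(b)$ $N_e$ preserves the span of each $e$-block, and its diagonal entries there are equal to the $e$-weight.
\end{Lem}
\begin{proof}
Moving a bead from $x$ to $x-h$ and then a bead from $x'$ to $x'+h$ changes $\ct$ by $h(x'+h-x)$. This vanishes only if the second move undoes the first, which gives $(a)$. Moves with $e\mid h$ preserve the $e$-core. The diagonal entry of $N_e$ counts the hooks of length divisible by $e$, and their number is the $e$-weight.
\end{proof}

\subsection{Multiplication by the divisor}
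Let $g=\sqrt{-t_1t_2}$, which is positive on $\CU$. Nakajima's operators and the stable envelope for the framing torus identify $H^*_T(X)$ with $\CF$ after localization \cite{mo}. We rescale Nakajima's creation operators $\alpha_{-l}(1)$ by $-g$, so that all basis vectors have the same cohomological degree.

The real parts of the tangent weights at the fixed points have the form $u_c-u_d+ma$, where $m\in\Z$, and $m\ne0$ if $c=d$. They do not vanish on $\CU$. Hence our identification is holomorphic and invertible in a complex neighborhood of $\CU$. At $\hbar=0$ the quantum product is classical, the stable envelope is diagonal, and the fixed point classes are proportional to the $s_\la$; see \cite{mo,vas}.

\begin{Thm}[\cite{op1}, {\cite[Theorem 14.1.1]{mo}}]
Quantum multiplication $D\star$ by $D=c_1(\mathcal O(1))$ differs by a scalar from
\begin{gather*}
\sM(q,t)=gJ+\sum_cu_cL_c+\hbar V(q),\\
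V(q)=\sum_{l\geqslant1}\frac l2\Bigl(\frac{q^l+1}{q^l-1}\,\beta_{-l}\beta_l+\sum_{c<d}\bigl(\alpha^c_{-l}\alpha^d_l-\alpha^d_{-l}\alpha^c_l\bigr)\Bigr).
\end{gather*}
The scalar is $\hbar n/2$ for $r>1$, and $\frac{\hbar n}2\frac{1+q}{1-q}$ for $r=1$.
\end{Thm}

For $|q|=1$ the operator $V(q)$ is skew-Hermitian, so $\sM(q,t)$ is Hermitian when $t\in\CU$. If $\zeta$ is a wall of order $b$, then
\begin{equation}\label{res}
V(\zeta e^{\xi})=N/\xi+\text{holomorphic},\qquad N=\sum_{l\geqslant1}\beta_{-bl}\beta_{bl}=N_{rb}|_{\CF}.
\end{equation}

The next lemma is also due to \cite{op1,mo}. We recall its proof.

\begin{Lem}\label{generic}
For generic $(q,t)$ the eigenvalues of $\sM$ are distinct.
\end{Lem}
\begin{proof}
We may treat $g$ and $\hbar$ as independent variables and set $g=0$. Then $\sM$ is a derivation, linear in the generators $p^c_l$. Put $f_l=(q^l+1)/(q^l-1)$. On the span of $p_l^1,\dots,p_l^r$ the eigenvalues are $l\gamma_{l,c}$, where
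\[
\gamma_{l,c}=u_c+\frac{\hbar l}2f_l+\frac{\hbar^2l^2}4(f_l^2-1)\sum_{d\ne c}\frac1{u_c-u_d}+O(\hbar^3).
\]
The functions $f_l$ are linearly independent, and so are the functions $f_l^2-1$. Suppose $\sum x_{l,c}\gamma_{l,c}=0$ with constant $x_{l,c}$. Order $\hbar$ gives $\sum_cx_{l,c}=0$, and order $\hbar^2$ gives $x_{l,c}=x_{l,d}$. Thus all $x_{l,c}$ vanish.
\end{proof}

\subsection{Simplicity of the spectrum}
For classes $\gamma,\delta$ let $\partial_\delta(\gamma\star)$ be the derivative of the big quantum product in the direction $\delta$. It is defined by four-point invariants. By symmetry and the divisor equation,
\begin{equation}\label{div}
\partial_\delta(D\star)=q\partial_q(\delta\star).
\end{equation}

\begin{Lem}\label{rational}
In a homogeneous basis of $H_T^*(X)$ over $\C[t]$, the operators $\gamma\star$ and $\partial_\delta(\gamma\star)$ have entries in $\C(q)[t]$.
\end{Lem}
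\begin{proof}
By Lemma \ref{generic}, every $\gamma\star$ is a polynomial $f(D\star)$ of degree less than $\dim\CF$. Hence $1$ is a cyclic vector for $D\star$, and $f$ is determined by $f(D\star)1=\gamma$. So $\gamma\star$ is rational in $(q,t)$. The same argument applies to the first order deformation in the direction $\delta$, by (\ref{div}). Since evaluation maps are proper, the Taylor coefficients in $q$ are polynomials in $t$ of bounded degree. Interpolation in $t$ finishes the proof.
\end{proof}

Let $\Sigma$ be the finite set consisting of the walls and the poles of these entries.

\begin{Prop}\label{simple}
For $t\in\CU$, $|q|=1$ and $q\notin\Sigma$, the algebra $QH(q,t)$ consists of normal operators and has simple spectrum. For fixed $t$, its eigenprojections extend analytically to all $\theta\in\R$.
\end{Prop}
\begin{proof}
The set of such $(q,t)$ is open in a real form of the parameter space. By Lemma \ref{generic}, the Hermitian operator $\sM$ has simple spectrum on a dense subset of it. There every $\gamma\star$ is normal, and by continuity it is normal everywhere. A commutative algebra of normal operators with a cyclic vector has simple spectrum.

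Now fix $t$ and choose $\gamma$ such that $\gamma\star$ has distinct eigenvalues for one value of $q$. After clearing denominators, $\gamma\star$ is an analytic family of normal matrices in $\theta$. Its eigenprojections are analytic by \cite[Theorem II.1.10]{ka}.
\end{proof}

As $\CU$ is convex, for each such $q$ we can label the eigenprojections $\Pi_\la(q,t)$ by $\la\in\CP$, requiring that $\Pi_\la$ projects onto $s_\la$ when $\kappa=0$. They are holomorphic near these points and homogeneous of degree $0$ in $t$. Let $E_\la$ be the corresponding eigenvalues of $\sM$.

The $E_\la$ need not be distinct. The following standard property of semisimple Frobenius structures (cf.\ \cite{gi}) compensates for this.

\begin{Lem}\label{rot}
For $\mu\ne\la$ there are matrices $B_{\mu\la}(q,t)$, holomorphic near all points of Proposition \ref{simple}, such that
\[
\Pi_\mu\,(q\partial_q\Pi_\la)=(E_\la-E_\mu)B_{\mu\la}.
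\]
\end{Lem}
\begin{proof}
Near a given point choose $\delta$ such that the eigenvalues $\delta_\la$ and $\delta_\mu$ of $\delta\star$ differ. Differentiate $[D\star,\delta\star]=0$ in the direction $\delta$ and use (\ref{div}). Multiplying by $\Pi_\mu$ on the left and by $\Pi_\la$ on the right gives
\[
(\delta_\la-\delta_\mu)^2\,\Pi_\mu(q\partial_q\Pi_\la)=(E_\la-E_\mu)\,\Pi_\mu\,\partial_\delta(\delta\star)\,\Pi_\la .
\]
This defines $B_{\mu\la}$ locally. The local definitions agree by Lemma \ref{generic}.
\end{proof}

Put
\[
\widehat\Pi_\la(q,t,z)=\Pi_\la+z\sum_{\mu\ne\la}(B_{\la\mu}-B_{\mu\la}).
\]
This matrix is homogeneous of degree $0$ in $(t,z)$. Comparing blocks gives
\begin{equation}\label{flat}
\widehat\Pi_\la^2\equiv\widehat\Pi_\la,\qquad zq\partial_q\widehat\Pi_\la\equiv[\sM,\widehat\Pi_\la]\pmod{z^2}.
\end{equation}

\section{Shift operators}\label{shift}

Put $\nabla(t)=zq\partial_q-\sM(q,t)$ and $\rho=(1,1,0,\dots,0)$. We use shift operators \cite{op2}, \cite[Chapter 8]{mo} in the form given by Iritani \cite[Section 3]{ir}.

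Call a cocharacter $\eta$ of $T$ \emph{admissible} if it pairs with all weights of $\C[X]$ with a fixed weak sign, as in loc.\ cit. Either $\rho$ or $-\rho$ is interior to the admissible cone. For admissible $\eta$ there is an operator $\mathbb S_\eta$ that intertwines $zq\partial_q-D\star$ at $t$ and at $t+z\eta$, with the following properties.
\begin{itemize}
\item In a homogeneous basis of $H_T^*(X;\mathbb Q)$, its entries are Laurent series in $q$ with coefficients in $\mathbb Q[t,z]$. It is homogeneous, with $\deg q=0$.
\item In the fixed point basis it equals $A(t+z\eta)\,\Delta\, A(t)^{-1}$. Here $A=1+O(q)$, and $\Delta$ is diagonal. Each entry of $\Delta$ is, up to sign, a monomial in $q$ and the forms $w+jz$, where $w$ is a tangent weight and $j\in\Z$.
\end{itemize}

\begin{Prop}\label{S}
Let $\eta$ be $\sigma$ or $\rho$. There is a matrix $S_\eta(q,t,z)$ on $\CF$ with
\[
\nabla(t+z\eta)\,S_\eta=S_\eta\,\nabla(t).
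\]
It is rational in $q$, with poles of bounded order at $0$, $\infty$ and the walls only. For all other $q$ it is holomorphic and invertible in $(t,z)$ near $\CU\times\{0\}$. It is homogeneous of degree $0$ in $(t,z)$, and real for real arguments.
\end{Prop}
\begin{proof}
Let $\eta$ first be admissible with $\hbar(\eta)=2m$ even. Multiplying $\mathbb S_\eta$ by powers of $q$ and $1-q$, we may replace $D\star$ by $\sM$. Set $z=1$.

For each generic $t$, the series $\mathbb S_\eta$ solves a linear differential equation in $q$ with regular singularities at $0$, $\infty$ and the walls. So it converges and continues analytically. Its degree in $t$ is bounded. By interpolation, the branches of its coefficients in $t$ span a finite-dimensional space of functions. Let $f$ be the characteristic polynomial of the monodromy around a wall on this space. It does not depend on $t$.

By (\ref{res}), for generic $t$ every branch near the wall has the form
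\[
H_{t+\eta}(\xi)\,\xi^{(\hbar+2m)N}\,C\,\xi^{-\hbar N}H_t(\xi)^{-1},
\]
with $H_t$ holomorphic and invertible, and $C$ constant. The monodromy multiplies the block of $C$ between the eigenvalues $\omega,\omega'$ of $N$ by $e^{2\pi i\hbar(\omega-\omega')}$. If $\omega\ne\omega'$ and $\hbar$ is generic, this number is not a root of $f$. So $C$ commutes with $N$, and every branch is meromorphic at every wall. Therefore $\mathbb S_\eta$ is rational in $q$.

The trace of $\sM$ is linear in $t$. Hence $\det\mathbb S_\eta$ is a function of $q$, with zeros and poles only at $0$, $\infty$ and the walls, times a function of $(t,z)$. Its leading term at $q=0$ shows that the second factor is invertible near $\CU\times\{0\}$.

Finally, $\sigma$ and $\rho$ are differences of admissible cocharacters with even $\hbar$. Compose the corresponding operators, pass to the basis of $\CF$, and multiply by a power of $g$.
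\end{proof}

At $z=0$ the matrix $S_\eta$ commutes with $\sM$. By Lemma \ref{generic} and continuity, it commutes with all $\Pi_\la$.

\begin{Lem}\label{compat}
Fix $q\notin\Sigma$ on the unit circle. Let $t\to\infty$ with $t/|t|$ in a compact subset of $\CU$. Then
\[
S_\sigma(q,t,1)\,\widehat\Pi_\la(q,t,1)\,S_\sigma(q,t,1)^{-1}=\widehat\Pi_\la(q,t+\sigma,1)+O(|t|^{-2}).
\]
\end{Lem}
\begin{proof}
By homogeneity it suffices to show that $S_\sigma\widehat\Pi_\la S_\sigma^{-1}$ and $\widehat\Pi_\la(q,t+z\sigma,z)$ agree modulo $z^2$. Both have constant term $\Pi_\la$, and both satisfy (\ref{flat}) with $\sM(q,t+z\sigma)$ in place of $\sM$. So their difference is $zZ+O(z^2)$, where $[\sM,Z]=0$ and $Z=\Pi_\la Z+Z\Pi_\la$. This forces $Z=0$ wherever $\sM$ has simple spectrum, and hence everywhere.
\end{proof}

\section{Pencils and their Stokes data}\label{pencils}

In this section $\mathcal B$ is a finite set and $\C^{\mathcal B}$ has the orthonormal basis $e_\la$. A \emph{pencil} is a pair $(K,\Omega)$ such that $K$ is real diagonal, $\Omega$ is Hermitian with integer eigenvalues, and $\Omega_{\la\mu}=0$ whenever $K_\la=K_\mu$. In particular $\Omega$ has zero diagonal. Let $\pr_\omega$ be the eigenprojections of $\Omega$. Let $F^{\geqslant\omega}$ and $F^{>\omega}$ be the corresponding sums of eigenspaces.

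\subsection{Adapted permutations}

\begin{Def}
Let $\pi$ be a permutation of $\mathcal B$ and $\omega\colon\mathcal B\to\Z$ a function. The pair $(\pi,\omega)$ is \emph{adapted} to the pencil if there are bases
\[
b^+_\la\in e_\la+\sum_{K_\mu<K_\la}\C e_\mu,\qquad b^-_\la\in e_\la+\sum_{K_\mu>K_\la}\C e_\mu
\]
such that each $F^{\geqslant j}$ is spanned by the $b^+_\la$ with $\omega(\la)\geqslant j$, and
\[
b^-_{\pi(\la)}\in\C^\times b^+_\la+F^{>\omega(\la)}\qquad\text{for all }\la .
\]
\end{Def}

\begin{Lem}\label{unique}
A pencil has at most one adapted pair.
\end{Lem}
\begin{proof}
Choose a total order on $\mathcal B$ refining the order of the $K_\la$. The span of the $e_{\la'}$ with $\la'\leqslant\la$ is also spanned by the corresponding $b^+_{\la'}$. The span of the $e_{\mu'}$ with $\mu'\geqslant\mu$ is also spanned by the corresponding $b^-_{\mu'}$. These two spaces induce subspaces of $F^{\geqslant j}/F^{>j}$ whose intersection has dimension
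\[
\#\{\la'\leqslant\la\mid \pi(\la')\geqslant\mu,\ \omega(\la')=j\}.
\]
These numbers depend only on the pencil, and they determine $\pi$ and $\omega$.
\end{proof}

\subsection{The differential equation}
For $k\in\C$ consider, on the universal cover of $\C^\times$, the equation
\begin{equation}\label{local}
\frac{d\Psi}{dy}=\Bigl(K+\frac{k\Omega}y\Bigr)\Psi .
\end{equation}
If $k\notin\R\setminus\{0\}$, it has a unique fundamental solution $\Phi_k(y)y^{k\Omega}$ with $\Phi_k$ entire and $\Phi_k(0)=1$. For every $k$ and $l\in\Z$, it has a unique fundamental solution $\Psi^{(l)}_k$ such that $\Psi^{(l)}_ke^{-yK}\to1$ as $y\to\infty$ in closed subsectors of $|\arg y-\pi/2-\pi l|<\pi$. See \cite{cdg} for the case of repeated eigenvalues; the blocks of $\Omega$ on the eigenspaces of $K$ vanish, so there is no formal monodromy.

For imaginary $k$ the equation is skew-Hermitian along the imaginary axis. Hence $\Phi_k(y)$ is unitary for imaginary $y$, and $\Psi^{(l)}_k$ is unitary on the ray $\arg y=\pi/2+\pi l$. For $\kappa>0$ we obtain unitary matrices
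\[
U^+(\kappa)=\Phi_{i\kappa}(i\kappa)^{-1}\Psi^{(0)}_{i\kappa}(\kappa e^{\pi i/2}),\qquad
U^-(\kappa)=\Phi_{i\kappa}(-i\kappa)^{-1}\Psi^{(1)}_{i\kappa}(\kappa e^{3\pi i/2}).
\]

We will use the following estimate twice.

\begin{Lem}\label{average}
There is a constant $C$, depending only on $K$, with the following property. Let $L\geqslant1$ and $CL\leqslant x_0<x_1$. On $[x_0,x_1]$ let $A(x)$ be diagonal and purely imaginary, and let $B(x)$ satisfy $B_{\la\mu}=0$ whenever $K_\la=K_\mu$. Suppose that $\|A\|,\|B\|\leqslant L/x$ and $\|B'\|\leqslant L/x^2$. Then the transports of $\Psi'=(iK+A+B)\Psi$ and of $\Psi'=(iK+A)\Psi$ between $x_0$ and $x_1$, in either direction, differ by at most $e^{CL^2/x_0}-1$.
\end{Lem}
\begin{proof}
Solve $[iK,Z]=B$ entrywise. For $C$ large we have $\|Z\|=O(L/x)$ and $\|Z\|\leqslant1/2$. The function $(1+Z)\Psi$ satisfies the equation with coefficient
\[
iK+A+(Z'+[Z,A]+ZB)(1+Z)^{-1}=iK+A+O(L^2/x^2).
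\]
The transport of $iK+A$ is unitary, so Gronwall's inequality gives the claim.
\end{proof}

Apply this to (\ref{local}) along the imaginary axis, with $L$ and $x_0$ of order $1+|k|$. It follows that $\Psi^{(l)}_k$ is entire in $k$. Continuing from $|y|=x_0$ along a path of length $O(|k|)$ on which the coefficients are bounded, we get, for $l\in\{-1,0,1\}$,
\begin{equation}\label{type}
\|\Psi^{(l)}_k(y)^{\pm1}\|\leqslant e^{C|k|}\qquad\text{if }|y|=|k|\geqslant1,\ |\arg y|\leqslant2\pi .
\end{equation}

\subsection{Rigidity}

\begin{Def}
A pencil is \emph{periodic} if there is a positive diagonal matrix $G$ with the following property. For every $k$ there is a matrix polynomial $\sS_k$ in $1/y$, with constant term $G^4$, which takes solutions of (\ref{local}) for $k$ to solutions for $k+4$.
\end{Def}

\begin{Thm}\label{rigid}
Let $(K,\Omega)$ be a periodic pencil. Suppose that a permutation $\pi$ and a function $\omega$ satisfy
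\begin{equation}\label{hyp}
\bigl|\bigl\langle U^-(\kappa)e_{\pi(\la)},\ \pr_{\omega(\la)}U^+(\kappa)e_\la\bigr\rangle\bigr|\to1\qquad(\kappa\to+\infty)
\end{equation}
for all $\la$. Then $(\pi,\omega)$ is adapted.
\end{Thm}
\begin{proof}
\emph{Step 1: two bases of solutions.} Put $\tilde\Psi^{(l)}_k=\Psi^{(l)}_kG^k$. By uniqueness, $\sS_k\tilde\Psi_k^{(l)}=\tilde\Psi^{(l)}_{k+4}$. So the Stokes matrices
\[
R^+=(\tilde\Psi^{(0)})^{-1}\tilde\Psi^{(-1)},\qquad R^-=(\tilde\Psi^{(1)})^{-1}\tilde\Psi^{(0)}
\]
are entire $4$-periodic functions of $k$. By (\ref{type}) they have exponential type. Hence they are Laurent polynomials in $v=e^{-\pi ik/2}$.

Let $\mathfrak n^+$ (resp.\ $\mathfrak n^-$) be the nilpotent algebra of matrices whose $(\mu,\la)$ entry vanishes unless $K_\mu<K_\la$ (resp.\ $K_\mu>K_\la$). Comparing asymptotics on the rays $\arg y=0$ and $\arg y=\pi$ gives $R^\pm\in1+\mathfrak n^\pm[v,v^{-1}]$. Solving entry by entry, as in the construction of Kazhdan--Lusztig bases, we find
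\[
P^\pm\in1+v^{-1}\mathfrak n^\pm[v^{-1}],\qquad Q^\pm\in1+\mathfrak n^\pm[v],\qquad R^\pm Q^\pm=P^\pm .
\]
Define fundamental solutions
\[
C^+_k=\tilde\Psi^{(0)}P^+=\tilde\Psi^{(-1)}Q^+,\qquad C^-_k=\tilde\Psi^{(1)}P^-=\tilde\Psi^{(0)}Q^- .
\]
They satisfy $\sS_kC^\pm_k=C^\pm_{k+4}$.

For $|\arg k|\leqslant\pi/2$ put $y^+=k$ and $y^-=e^{\pi i}k$. For imaginary $k$ define $W^\pm(k)$ by
\begin{equation}\label{W}
C^\pm_k(y)=\Phi_k(y)\,(y/y^\pm)^{k\Omega}\,W^\pm(k).
\end{equation}
Evaluate this at $y=y^\pm$, with $k=i\kappa$ and $v=e^{\pi\kappa/2}$. For $\kappa>0$ we find that $W^\pm$ is a unitary matrix times $P^\pm(v)$, where $v>1$. For $\kappa<0$ it is a unitary matrix times $Q^\pm(v)$, where $0<v<1$. Thus $W^\pm$ and their inverses are bounded on the imaginary axis, and
\begin{equation}\label{Wlim}
W^\pm(i\kappa)=U^\pm(\kappa)G^{i\kappa}+o(1)\qquad(\kappa\to+\infty).
\end{equation}
By (\ref{W}), $W^\pm$ extends continuously to $k=0$, with $W^\pm(0)=P^\pm(1)$.

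\emph{Step 2: the subspace $W^\pm(k)^{-1}F^{\geqslant j}$ does not depend on $k$.} Let $d=\dim F^{\geqslant j}$, and let $K$ and $\Omega$ act on $\bigwedge^d\C^{\mathcal B}$ as derivations. A unit vector $f_0$ spanning $\bigwedge^dF^{\geqslant j}$ is an eigenvector of $\Omega$ with the largest eigenvalue, say $s$. Define $f_m$ by
\[
\bigl(m+k(s-\Omega)\bigr)f_m=Kf_{m-1}.
\]
For $\Re k\geqslant0$ the inverse of the operator on the left has norm at most $1/m$. So $f(k,y)=\sum f_my^m$ is holomorphic in $k$ and bounded by $e^{\|K\||y|}$. The function $y^{ks}f$ solves the $d$-th exterior power of (\ref{local}). For nonreal $k$ we have $f=\bigwedge^d\Phi_k(y)f_0$.

Consider
\[
h(k)=\textstyle\bigwedge^d C^\pm_k(y^\pm)^{-1}\,f(k,\pm k).
\]
This is $(y^\pm)^{-ks}$ times the coordinate vector of the solution $y^{ks}f$. It is therefore holomorphic for $\Re k>0$ and continuous for $\Re k\geqslant0$. It has exponential type by (\ref{type}). On the imaginary axis it equals $\bigwedge^dW^\pm(k)^{-1}f_0$, so it is bounded there.

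For nonreal $k$, the vector $h(k)$ represents, in the basis $C^\pm_k$, the sum of the eigenspaces of the monodromy of (\ref{local}) with eigenvalues $e^{2\pi ikj'}$, $j'\geqslant j$. These eigenvalues are $4$-periodic in $k$, and $\sS_k$ is single valued. Hence $h(k+4)$ is proportional to $h(k)$.

Fix a nonreal $k_0$ with $\Re k_0>0$, and a linear form $\ell$ vanishing on $h(k_0)$. Then $\ell\circ h$ vanishes on $k_0+4\Z_{\geqslant0}$. By Carlson's theorem, a function of exponential type in the right half-plane that is bounded on the boundary and vanishes on such a progression is zero. (By the Phragm\'en--Lindel\"of principle it becomes bounded after multiplication by some $e^{-Ck}$, and its zeros violate the Blaschke condition.) So the line spanned by $h(k)$ is constant, as claimed.

Now let $\kappa\to+\infty$ and use (\ref{hyp}) and (\ref{Wlim}) to identify the constant subspace. We obtain, for all imaginary $k$,
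\begin{equation}\label{span}
F^{\geqslant j}=\operatorname{span}\{W^+(k)e_\la\mid\omega(\la)\geqslant j\}=\operatorname{span}\{W^-(k)e_{\pi(\la)}\mid\omega(\la)\geqslant j\}.
\end{equation}

\emph{Step 3: comparison of the two bases.} The transition matrix $Z=(C^-)^{-1}C^+=(Q^-)^{-1}P^+$ is a Laurent polynomial in $v$. By (\ref{W}), $Z=(W^-)^{-1}e^{\pi ik\Omega}W^+$ for imaginary $k$. If $\omega(\la)=\omega(\mu)=j$, then (\ref{span}) gives
\[
v^{2j}Z_{\pi(\mu),\la}=\bigl((W^-)^{-1}W^+\bigr)_{\pi(\mu),\la}.
\]
The left side is a Laurent polynomial in $v$, and the right side is bounded for $0<v<\infty$. So both are constant. By (\ref{hyp}) and (\ref{Wlim}), the constant has absolute value $\delta_{\la\mu}$.

Finally put $k=0$, and let $b^\pm_\la$ be the columns of $W^\pm(0)=P^\pm(1)$. They have the required triangular form. By (\ref{span}) and the last paragraph, they show that $(\pi,\omega)$ is adapted.
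\end{proof}

\section{The pencil at a root of unity}\label{root}

Let $\mathcal B$ be an $e$-block of $e$-weight $w$. By Lemma \ref{beads}, the operators $\ct$ and $N_e-w$ form a pencil on the span of the $s_\la$, $\la\in\mathcal B$. Periodicity and adapted pairs do not change if we multiply $\ct$ by a positive number or add a constant to it.

\subsection{Periodicity}

\begin{Prop}\label{periodic}
The pencil $(\ct,N_e-w)$ is periodic.
\end{Prop}
\begin{proof}
By Section \ref{abacus}, the block $\mathcal B$ is the set $\CP$ for the variety $\mathfrak M(e,w)$ and a suitable chamber. So we may assume that $r=e$ and $n=w$, and that the pencil is $(K,\Omega)$ with $\Omega=N-n$, where $N$ is the residue at $q=1$.

Fix $k$. Put $q=e^\xi$ and $t=\sigma+zk\rho/2$. Then $\hbar=zk$ and $g=r+O(z^2)$, and the shift by $z\rho$ replaces $k$ by $k+2$. Put
\[
S(\xi,z)=\xi^{-2n}S_\rho(e^\xi,t,z),\qquad \tilde V=V-n/\xi=\Omega/\xi+\text{holomorphic}.
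\]
By Proposition \ref{S}, $S$ is holomorphic in $z$, has a pole of bounded order at $\xi=0$, and satisfies
\begin{equation}\label{int}
z\partial_\xi S=[K,S]+z\bigl((k+2)\tilde VS-kS\tilde V\bigr)+z^2\bigl(a_1(z)JS-a_2(z)SJ\bigr)
\end{equation}
with holomorphic scalar functions $a_1,a_2$.

The matrix $S(\xi,0)$ is independent of $k$ and real for real $\xi$. It is diagonal, because it commutes with the projections $\Pi_\la(q,\sigma)$. The diagonal part of the coefficient of $z$ in (\ref{int}) reads
\[
\partial_\xi S_{\la\la}(\xi,0)=2\tilde V_{\la\la}\,S_{\la\la}(\xi,0).
\]
The function $\tilde V_{\la\la}$ is holomorphic at $0$, since $\Omega_{\la\la}=0$. So $S(\xi,0)$ is holomorphic at $\xi=0$, and its value $G_0$ there is an invertible real diagonal matrix.

Expand $S$ in $\xi$ and $z$, and let $z^d\,\sS(\xi/z)$ be its homogeneous component of lowest total degree. Then $d\leqslant0$, and $\sS(y)$ is a nonzero Laurent polynomial of degree at most $d$. By (\ref{int}), it takes solutions of (\ref{local}) for $k$ to solutions for $k+2$. Along the positive imaginary axis, solutions stay bounded as $y\to\infty$, and no nonzero solution tends to $0$. So $d<0$ is impossible. Thus $d=0$, and the constant term of $\sS$ is $G_0$. Composing two such operators proves the proposition, with $G^4=G_0^2$.
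\end{proof}

\subsection{The adapted permutation}

\begin{Prop}\label{mull}
The map $\wc_e$ preserves $\mathcal B$. Together with the function $\mu+e\nu\mapsto e|\nu|-w$, it is adapted to $(\ct,N_e-w)$.
\end{Prop}
\begin{proof}
For $e=1$ the block has $N_1=w$, the map $\wc_1$ is the identity, and $b_\la^\pm=s_\la$ will do. Let $e\geqsl<br>
2$. Let $\chi_\la\in\Lambda$ be the character of the simple module of highest weight $\la$ over the $q$-Schur algebra, in characteristic zero and at a primitive $e$-th root of unity. We use three standard facts \cite{do,ma}.
\begin{enumerate}
\item $\chi_\la-s_\la$ is a combination of the $s_\mu$ with $\mu$ in the $e$-block of $\la$ and strictly below $\la$ in the dominance order. Such $\mu$ have $\ct(\mu)<\ct(\la)$.
\item For $e$-restricted $\mu$ we have $\chi_{\mu+e\nu}=\chi_\mu\cdot s_\nu[p_e]$, where $[p_e]$ denotes the substitution $p_l\mapsto p_{el}$.
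\item The Schur functor sends $s_\la$ to the class of the Specht module. It sends $\chi_\mu$ to $[D_\mu]$ if $\mu$ is $e$-restricted, and to $0$ otherwise. It intertwines the ring involution $\iota\colon s_\la\mapsto s_{\la'}$ with the sign twist.
\end{enumerate}

Let $I_j\subset\Lambda$ be the sum of the eigenspaces of $N_e$ with eigenvalues at least $ej$. It is the ideal generated by the $s_\nu[p_e]$ with $|\nu|\geqslant j$. By (2), $\chi_{\mu+e\nu}\in I_{|\nu|}$. In particular the $\chi_\mu$ with $\mu$ restricted span $\Lambda/I_1$. By Glaisher's identity, restricted partitions are equinumerous with partitions having no part divisible by $e$. So these $\chi_\mu$ form a basis of $\Lambda/I_1$. It follows that $I_j$ is spanned by the $\chi_{\mu+e\nu}$ with $|\nu|\geqslant j$.

By (3), $I_1$ is therefore the kernel of the Schur functor, and
\[
\iota(\chi_{\mathsf m_e(\mu)})\equiv\chi_\mu\pmod{I_1}.
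\]
Put $b^+_\la=\chi_\la$ and $b^-_\la=\iota(\chi_{\la'})$. By (1), these vectors are triangular in the required sense, and each is supported on a single block. Since $\iota(s_{\nu'}[p_e])=\pm s_\nu[p_e]$, for $\la=\mu+e\nu$ we get
\[
b^-_{\wc_e(\la)}=\pm\,\iota(\chi_{\mathsf m_e(\mu)})\,s_\nu[p_e]\equiv\pm\, b^+_\la\pmod{I_{|\nu|+1}}.
\]
The right side is nonzero modulo $I_{|\nu|+1}$, and the $I_j$ are compatible with the decomposition into blocks. So $\wc_e(\la)$ lies in the block of $\la$, and the proposition follows.
\end{proof}

\section{Monodromy}\label{monodromy}

\subsection{Transition probabilities}
Fix $t^0\in\CU$ with $\hbar(t^0)=i$. Fix $\theta_-<\theta_0<\theta_+$ such that $q_\pm=e^{2\pi i\theta_\pm}\notin\Sigma$ and $[\theta_-,\theta_+]$ contains no wall except possibly $\theta_0$. Let $N$ be the residue (\ref{res}) at $\theta_0$, with $N=0$ if $\theta_0$ is not a wall. In this section $\pr_\omega$ denotes the eigenprojections of $N$.

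Continue $\Pi_\la(q_+,t^0)$ analytically from $\theta_+$ to $\theta_-$. It ends at $\Pi_{\pi(\la)}(q_-,t^0)$ for some permutation $\pi$ of $\CP$. At $\theta_0$ it commutes with $N$, so its image lies in an eigenspace of $N$. Call the eigenvalue $\omega(\la)$. We have to find $\pi$ and $\omega$.

For $t\in\CU$ with $\hbar=i\kappa$, consider the quantum differential equation at $z=1$:
\begin{equation}\label{qde}
\partial_\theta\Psi=2\pi i\,\sM(e^{2\pi i\theta},t)\,\Psi .
\end{equation}
Its residue at $\theta_0$ is $i\kappa N$, which is nonresonant. So on both sides of $\theta_0$ it has the unitary fundamental solution
\[
Y_t(\theta)=H_t(\theta)\,|\theta-\theta_0|^{i\kappa N},\qquad H_t\text{ analytic},\quad H_t(\theta_0)=1.
\]
Define
\[
A^\pm_\la(t)=Y_t(\theta_\pm)^{-1}\,\widehat\Pi_\la(q_\pm,t,1)\,Y_t(\theta_\pm),\qquad
\mathsf p_\la(t)=\tr\bigl(A^-_{\pi(\la)}(t)\,\pr_{\omega(\la)}\,A^+_\la(t)\bigr).
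\]
We compare two limits of $\mathsf p_\la$. The first is the adiabatic theorem with level crossings, which goes back to Born and Fock.

\begin{Lem}\label{adiabatic}
$\mathsf p_\la(\kappa t^0)\to1$ as $\kappa\to+\infty$.
\end{Lem}
\begin{proof}
By Proposition \ref{simple} there is an analytic orthonormal basis $\psi_j(\theta)$ of joint eigenvectors at $t^0$, on all of $[\theta_-,\theta_+]$. We may assume that $\langle\psi_j,\psi_j'\rangle=0$. Let $E_j(\theta)$ be the eigenvalues of $\sM(e^{2\pi i\theta},t^0)$. They are real meromorphic functions. By Lemma \ref{rot}, $\langle\psi_l,\psi_j'\rangle$ vanishes identically whenever $E_l\equiv E_j$.

Work on one side of $\theta_0$. Write a solution of (\ref{qde}) at $t=\kappa t^0$ as $\sum_j c_je^{i\kappa\phi_j}\psi_j$, where $\phi_j'=2\pi E_j$. Then $c'=-Bc$, with
\[
B_{lj}=e^{i\kappa(\phi_j-\phi_l)}\langle\psi_l,\psi_j'\rangle
\]
(the form being linear in its second argument). The matrix $B$ is bounded and skew-Hermitian. In each nonzero entry the phase has only finitely many stationary points. By the Riemann--Lebesgue lemma, the integrals of $B$ over subintervals tend to $0$ uniformly as $\kappa\to\infty$. Integration by parts now shows that $c$ is constant up to $o(1)$, uniformly up to $\theta_0$.

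Let $\Pi^j(\theta)$ be the projection onto $\psi_j(\theta)$. We have shown that $Y^{-1}\Pi^jY$ is constant up to $o(1)$ on each side. As $\theta\to\theta_0$ it tends to $\Pi^j(\theta_0)$, since this projection commutes with $N$. Moreover $\widehat\Pi_\la(q_\pm,\kappa t^0,1)=\Pi_\la(q_\pm,t^0)+O(1/\kappa)$. Hence $A^+_\la$ and $A^-_{\pi(\la)}$ tend to the same rank one projection, whose image lies in that of $\pr_{\omega(\la)}$.
\end{proof}

\begin{Lem}\label{invariance}
$\mathsf p_\la(\kappa t^0+j\sigma)=\mathsf p_\la(\kappa t^0)+O(1/\kappa)$ for $\kappa$ large, uniformly in $j\in\Z_{\geqslant0}$.
\end{Lem}
\begin{proof}
The shift by $\sigma$ preserves $\hbar$. The function $H_{t+\sigma}^{-1}S_\sigma H_t$ is meromorphic at $\theta_0$. Its $m$-th Laurent coefficient $S_m$ satisfies $mS_m=i\kappa[N,S_m]$. So this function is a constant $S_0$ commuting with $N$, and $S_\sigma Y_t=Y_{t+\sigma}S_0$ on both sides of $\theta_0$.

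The points $t=\kappa t^0+j\sigma$ lie in the cone over the segment $[t^0,\sigma]\subset\CU$. Since $Y$ is unitary, Lemma \ref{compat} gives
\[
A^\pm_\la(t+\sigma)=S_0\,A^\pm_\la(t)\,S_0^{-1}+O(|t|^{-2}).
\]
The $A^\pm_\la$ are bounded, so $\mathsf p_\la(t+\sigma)-\mathsf p_\la(t)=O((\kappa+j)^{-2})$. Now sum over $j$.
\end{proof}

\subsection{Passing to the pencil}
If $\theta_0$ is a wall with denominator $b$, put $e=rb$. The set $\CP$ is a union of $e$-blocks. Let $U^\pm(\kappa)$ be the direct sum of the matrices attached to the pencils $(K,N-w)$ of these blocks. If $\theta_0$ is not a wall, use the pencil $(K,0)$, for which $U^\pm=1$. Let $O^\pm_\la(\kappa)$ be the orthogonal projection onto $U^\pm(\kappa)s_\la$.

\begin{Lem}\label{confluence}
For fixed $\kappa>0$,
\[
\lim_{j\to\infty}\mathsf p_\la(\kappa t^0+j\sigma)=\tr\bigl(O^-_{\pi(\la)}(\kappa)\,\pr_{\omega(\la)}\,O^+_\la(\kappa)\bigr).
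\]
\end{Lem}
\begin{proof}
At $t=\kappa t^0+j\sigma$ we have $\sM=jK+K_j+i\kappa V$, where $K_j$ is real, diagonal, independent of $\theta$ and bounded in $j$. In the variable $x=2\pi j(\theta-\theta_0)$, the coefficient of (\ref{qde}) tends to $iK+i\kappa N/x$. The difference is holomorphic and tends to $0$ on compact subsets of the complex $x$-plane.

The limiting equation is (\ref{local}) with $y=ix$ and $k=i\kappa$, up to a scalar factor $|x|^{i\kappa w}$ on each block. This factor does not affect projections. By the Frobenius recursion, for fixed $x\ne0$,
\[
Y_t\,(2\pi j)^{i\kappa N}\to Y^0(x):=\Phi_{i\kappa}(ix)\,|x|^{i\kappa N}.
\]

Let $O_\la$ be the projection onto $s_\la$. By Lemma \ref{beads}$(a)$, Lemma \ref{average} applies on the interval from $x$ to $2\pi j(\theta_\pm-\theta_0)$, with $L$ independent of $j$. So the transport along this interval commutes with $O_\la$ up to $O(1/|x|)$, uniformly in $j$. Also $\widehat\Pi_\la(q_\pm,t,1)\to O_\la$, because $t/j\to\sigma$. Letting first $j$ and then $|x|$ tend to infinity, we obtain
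\[
(2\pi j)^{-i\kappa N}A^\pm_\la\,(2\pi j)^{i\kappa N}\ \to\ \lim_{x\to\pm\infty}Y^0(x)^{-1}O_\la Y^0(x)=\kappa^{-i\kappa N}O^\pm_\la(\kappa)\,\kappa^{i\kappa N}.
\]
These conjugations are the same for both signs and commute with $\pr_{\omega(\la)}$. So they do not change the trace.
\end{proof}

\subsection{Description of the monodromy}

\begin{Thm}\label{main}
If $\theta_0$ is not a wall, then $\pi$ is the identity. If $\theta_0$ is a wall with denominator $b$ and $e=rb$, then for $\la=\mu+e\nu$ we have
\[
\pi(\la)=\wc_e(\la),\qquad \omega(\la)=e|\nu| .
\]
\end{Thm}
\begin{proof}
By Lemmas \ref{adiabatic}, \ref{invariance} and \ref{confluence},
\[
\tr\bigl(O^-_{\pi(\la)}(\kappa)\,\pr_{\omega(\la)}\,O^+_\la(\kappa)\bigr)\to1\qquad(\kappa\to+\infty).
\]
If $\theta_0$ is not a wall, then $O^\pm_\la=O_\la$, and so $\pi(\la)=\la$.

If $\theta_0$ is a wall, the limit shows that $\pi$ preserves each $e$-block, and that $(\pi,\omega-w)$ satisfies (\ref{hyp}) on a block of weight $w$. The pencil of the block is periodic by Proposition \ref{periodic}. So $(\pi,\omega-w)$ is adapted by Theorem \ref{rigid}. It remains to apply Lemma \ref{unique} and Proposition \ref{mull}.
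\end{proof}

The eigenlines do not change when $t$ is multiplied by a positive number, and complex conjugation together with $\theta\mapsto-\theta$ is not needed for $\kappa>0$. So the theorem applies to every $t\in\CU$ with $\kappa>0$, which proves Theorems \ref{B} and \ref{Cthm}. The constancy of the labels between walls for all $\kappa$ follows as well, since the eigenprojections are continuous in $t\in\CU$ and algebraic in $(q,t)$, and Lemmas \ref{adiabatic}--\ref{confluence} with $N=0$ hold equally for $\hbar(t^0)=-i$. This completes the proof of Theorem \ref{A}.

\begin{Rem}
The formula for $\omega$ gives the polar part of each branch. The eigenvalue of $\sM$ labeled $\mu+e\nu$ for $\theta>\theta_0$ equals
\[
\frac{\kappa\,e|\nu|}{2\pi(\theta-\theta_0)}+O(1).
\]
\end{Rem}

\appendix
\section{Notation}
\begin{itemize}
\item $\CU$, the cone of unitary equivariant parameters; $\sigma$, $\rho$, cocharacters of $T$
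\item $\CF$, the degree $n$ part of the rank $r$ Fock space; $\CP$, the partitions labeling its basis
\item $\sM$, $V$, multiplication by the divisor up to a scalar, and its coefficient of $\hbar$
\item $K$, $N$, the operator $\sM$ at $t=\sigma$, and the residue of $V$ at a wall
\item $\Pi_\la$, $\widehat\Pi_\la$, eigenprojections and their first corrections
\item $S_\sigma$, $S_\rho$, shift operators
\item $\mathsf m_e$, $\wc_e$, the Mullineux involution and the extended Mullineux map
\end{itemize}

\end{document}
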